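\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theor}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\kt}{\mathcal{T}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\kh}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sub}{\subseteq}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
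\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}

\title{Noether--Lefschetz theory for smooth tropical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the divisor class group of every smooth tropical surface in $\rr^3$: it is a lattice of equilibrium stresses on the dual triangulation. This gives a tropical Noether--Lefschetz theorem in each degree $\delta\geq4$, and shows exactly for which triangulations it fails. We also prove that tropical cycles whose stress has maximal rank lift to divisors on algebraic surfaces. It follows that, in every characteristic, the surfaces of degree $\delta$ in $\pp^3$ with Picard number at least two are Zariski dense.
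\end{abstract}

\section{Introduction}
This paper is about the tropical form of two theorems on smooth complex surfaces of degree $\delta\geq4$ in $\pp^3$:
\begin{enumerate}[(I)]
\item On a very general surface, every curve is a complete intersection,
\item The surfaces which carry other curves are dense.
\end{enumerate}
The first is the theorem of Noether and Lefschetz, which Deligne \cite{Del1} extended to generic surfaces in any characteristic. The second is due to Ciliberto, Harris and Miranda for the Zariski topology, and to Green for the Euclidean topology (see \cite{CHM}).

Vigeland \cite{Vig} found open sets of smooth tropical surfaces of every degree which contain tropical lines, so (I) cannot hold tropically as it stands. The positions of lines on general tropical surfaces have since been classified \cite{PV}, and obstructions to lifting such curves were found in \cite{BK,BS}. As for curves of arbitrary degree, Jell, Rau and Shaw \cite{JRS} proved a tropical Lefschetz $(1,1)$-theorem, and used it to find tropical quartics of each Picard number from 1 to 19.

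Let $X\sub\rr^3$ be a smooth tropical surface. Its {\em class group} $\Cl(X)$ consists of the tropical 1-cycles on $X$ modulo divisors of rational functions. It corresponds to the Picard group of a surface in $\pp^3$ modulo the hyperplane class. The coefficients of $X$ lift the dual triangulation to $\rr^4$, where we may regard its edges as a framework of bars. With the boundary conditions of Definition \ref{def:stress}, we have:

\begin{theor}
The class group of a smooth tropical surface is the lattice of integral stresses on its lifted triangulation.
\end{theor}

On a very general surface, the stresses that remain are those supported on {\em diagonals}, the edges which cross the Newton polytope from one boundary point to another. This accounts for Vigeland's examples, and gives the following answer concerning (I). The first assertion was known for $\delta=4$ by \cite{JRS}.

\begin{theor}
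For every $\delta\geq4$ there is an open cone of smooth tropical surfaces of degree $\delta$ whose very general member has trivial class group. There is another open cone on which the class group always has rank at least $\frac13(\delta-1)(\delta-2)(\delta-6)$.
\end{theor}

We then ask which tropical cycles come from algebraic geometry. Criteria are known for curves in planes (see e.g. \cite{BG}) and in abelian surfaces \cite{Nis}. Ours applies to all smooth tropical surfaces in $\rr^3$, in any characteristic. It uses the {\em stress matrix}, whose rank is familiar from Connelly's test for global rigidity \cite{Con}. Here it plays the part of the multiplication map in Green's proof of (II).

\begin{theor}
Let $C$ be a cycle on a smooth tropical surface $X$, both defined over $\qq$. If the stress matrix of $C$ has maximal rank, then $(X,C)$ is the tropicalization of an algebraic surface with a divisor.
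\end{theor}

The divisor is the difference of an effective curve and a complete intersection. We do not claim that it is effective when $C$ is, and we leave open which cycles of smaller rank can be lifted. The theorem is enough to carry (II) over to positive characteristic:

\begin{theor}
Over any algebraically closed field, the smooth surfaces of degree $\delta\geq4$ in $\pp^3$ with Picard number at least two are Zariski dense.
\end{theor}

For K3 surfaces, much finer results on jumps of the Picard number in characteristic $p$ are available \cite{MST,JSY}. For $\delta\geq5$ we know of no earlier proof in positive characteristic.

Sections \ref{sec:pol} and \ref{sec:trop} contain the definitions we need from convex and tropical geometry. Two technical sections follow: in Section \ref{sec:constr} we construct three triangulations, and in Section \ref{sec:rank} we find stresses of maximal rank. The four theorems are proved, in the order stated, in Sections \ref{sec:class} to \ref{sec:dense}.

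\section{Lattice polytopes and stresses}\label{sec:pol}
\subsection{Triangulations}
Let $\Delta\sub\rr^3$ be a three-dimensional lattice polytope. We write $\ka$ for its set of lattice points, $\ka^\circ$ for the set of interior ones, and $p_g=|\ka^\circ|$. A {\em facet point} is a lattice point $a$ in the relative interior of a facet, and $\nu_a$ denotes the primitive outward normal vector of that facet.

A function $\la\in\rr^\ka$ induces a regular subdivision of $\Delta$, by projection of the upper faces of the convex hull of the points $\hat a=(a,\la_a)$. As in \cite{Vig}, a regular triangulation into tetrahedra of volume $\frac16$ is called an {\em RE-triangulation} (regular and elementary). The functions inducing a given RE-triangulation $\kt$ form an open cone $K(\kt)\sub\rr^\ka$. An edge of $\kt$ is {\em inner} if it is not contained in $\partial\Delta$. A {\em diagonal} is an inner edge with both endpoints in $\partial\Delta$.

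Our main example is the simplex
$$\Ga_\delta=\conv(\{(0,0,0),(\delta,0,0),(0,\delta,0),(0,0,\delta)\}).$$
On it we use the homogeneous coordinates $a_1,a_2,a_3$ and $a_4=\delta-a_1-a_2-a_3$. The facet $a_i=0$ is denoted $F_i$, and its primitive outward normal vector $\nu_i$.

\subsection{Stresses}
\begin{dfn}\label{def:stress}
Let $\kt$ be an RE-triangulation, and $\la\in K(\kt)$. A {\em stress} assigns a number $\om_{ab}=\om_{ba}$ to each inner edge $ab$, in such a way that
\begin{align}
\textstyle\sum_b\om_{ab}\,(b-a)&=0 &&\text{for all $a\in\ka^\circ$,}\tag{S1}\\
\textstyle\sum_b\om_{ab}\,\inner{b-a}{\nu_a}&=0 &&\text{for all facet points $a$,}\tag{S2}\\
\textstyle\sum_b\om_{ab}\,(\la_b-\la_a)&=0 &&\text{for all $a\in\ka^\circ$.}\tag{S3}
\end{align}
The sums run over the inner edges at $a$. The lattice of integral stresses is denoted $S(\la)$.
\end{dfn}

Conditions (S1) and (S3) say that the forces along the lifted edges are in equilibrium at $\hat a$. Only (S3) depends on $\la$.

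\begin{dfn}
The {\em stress matrix} of $\om$ is the linear map
$$\Omega_\om\colon\rr^\ka\to\rr^{\ka^\circ},\qquad (\Omega_\om\mu)_a=\textstyle\sum_b\om_{ab}(\mu_b-\mu_a).$$
We say that $\om$ has {\em maximal rank} if $\rank\Omega_\om=p_g$.
\end{dfn}

\section{Tropical surfaces and their cycles}\label{sec:trop}
\subsection{Smooth tropical surfaces}
For the facts recalled here, see \cite{MS} or \cite[Section 3]{Vig}. Let $\kt$ be an RE-triangulation of $\Delta$, let $\la\in K(\kt)$, and put
$$\ell_a(x)=\la_a+\inner{a}{x},\qquad f=\max_{a\in\ka}\ell_a.$$
The non-linear locus $X=X_\la$ of $f$ is a {\em smooth tropical surface}. It has {\em degree} $\delta$ if $\Delta=\Ga_\delta$.

The regions $R_a=\{f=\ell_a\}$ subdivide $\rr^3$. This subdivision is dual to $\kt$, and $X$ is its 2-skeleton. The 2-cell dual to an edge $ab$ is $\sigma_{ab}=R_a\cap R_b$. We orient it as part of $\partial R_a$, so that $\sigma_{ba}=-\sigma_{ab}$. A cell is bounded exactly when its dual simplex is not contained in $\partial\Delta$. A triangle in a facet of $\Delta$ is dual to a ray, whose direction is the outward normal of the facet. An unbounded 2-cell has two rays in its boundary, and we call it a {\em strip} if they are parallel. This happens when the dual edge lies in only one facet of $\Delta$.

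Let $X^b$ be the complex of bounded cells of $X$. It is a deformation retract of $X$.

\begin{lem}\label{lem:top}
For any abelian group $G$ we have $H^1(X,G)=0$, and evaluation on the spheres $\partial R_a$, $a\in\ka^\circ$, is an isomorphism $H^2(X,G)\to G^{\ka^\circ}$.
\end{lem}
\begin{proof}
Let $B$ be the union of $X^b$ and the bounded regions. By duality, the cellular cochain complex of $B$ is the simplicial chain complex of $(\Delta,\partial\Delta)$ read backwards. Hence $H^i(B,G)=H_{3-i}(\Delta,\partial\Delta;G)=0$ for $i>0$. Both claims follow, as $X^b$ is the 2-skeleton of $B$.
\end{proof}

\subsection{Cycles and rational functions}
All polyhedra will have rational slopes, and all complexes will be finite. Let $\Aff$ be the group of functions $\inner{m}{x}+r$, where $m\in\zz^3$ and $r\in\rr$. A {\em rational function} on a polyhedral set is a continuous function which agrees with an element of $\Aff$ on each cell of some subdivision.

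A {\em cycle} on $X$ is a one-dimensional polyhedral complex in $X$, with integral weights on its edges, which is balanced at every vertex. Cycles are considered up to subdivision and removal of edges of weight zero. A cycle is {\em defined over $\qq$} if its vertices can be taken in $\qq^3$.

A rational function $\ph$ on $X$ defines a cycle $\dv\ph$, as follows \cite{AR}. Subdivide $X$ so that $\ph$ is affine on the cells, and let $\ep$ be an edge, with adjacent 2-cells $\tau_i$. Choose lattice vectors $n_i$ pointing into $\tau_i$, each generating the lattice of $\tau_i$ modulo that of $\ep$. Their sum $n$ is parallel to $\ep$, and the weight of $\ep$ is
$$\textstyle\sum_i\partial_{n_i}(\ph|_{\tau_i})-\partial_n(\ph|_\ep),$$
where $\partial_n$ is the derivative along $n$. The cycles $\dv\ph$ are called {\em principal}, and the {\em class group} $\Cl(X)$ is the group of cycles modulo the principal ones.

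The next two lemmas are standard (cf. \cite{Sha,JRS}). We prove them in the form in which they will be used.

\begin{lem}\label{lem:local}
Near any point of $X$, every cycle is the divisor of a rational function. This {\em local equation} is unique up to adding the restriction of an element of $\Aff$.
\end{lem}
\begin{proof}
The question concerns the tangent cone of $X$ at the point. In suitable lattice coordinates, this is the non-linear locus of $\max(0,x_1,\dotsc,x_j)$, where $1\leq j\leq3$. Consider a unimodular fan supported on it. For each primitive ray generator $u$, let $\ph_u$ be the function, linear on the cones, which is 1 at $u$ and 0 at the other generators. We claim that $\dv$ is an isomorphism from the group generated by the $\ph_u$, modulo linear functions, to the group of cycles supported on the rays.

For $j=1$ or $3$, start with a fan having three or four rays with sum zero. Both groups are then infinite cyclic, generated by $\ph_u$ and by $\dv\ph_u$, which is the sum of all the rays. For $j=2$, start with rays $u_1,u_2,u_3,z,-z$, where $u_1+u_2+u_3=0$. The first group has the basis $\ph_{u_1},\ph_z$. Their divisors $[z]+[-z]$ and $[u_1]+[u_2]+[u_3]$ are a basis of the second.

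If a cone with generators $u,u'$ is subdivided by $u+u'$, then the first group gains a free summand generated by $\ph_{u+u'}$. The second gains one generated by $\dv\ph_{u+u'}=[u]+[u']-[u+u']$. So the claim persists. Any finite set of rational rays can be reached by such subdivisions, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:extend}
A rational function $\theta$ on a polyhedral set $P\sub\rr^3$ which is Lipschitz for the Euclidean distance extends to a rational function on $\rr^3$.
\end{lem}
\begin{proof}
Subdivide $P$ so that $\theta$ agrees with some $\theta_\tau\in\Aff$ on each cell $\tau$. Write $\tau=\{h_1\leq0,\dotsc,h_r\leq0\}$ with $h_i\in\Aff$, and put $d_\tau=\max(0,h_1,\dotsc,h_r)$. Then $d_\tau$ is at least a positive multiple of the distance to $\tau$. On $P$, the difference $\theta_\tau-\theta$ is at most a multiple of that distance. Hence $\max_\tau(\theta_\tau-Nd_\tau)$ extends $\theta$ for large integers $N$.
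\end{proof}

\section{Three regular elementary triangulations}\label{sec:constr}
The first triangulation of $\Ga_\delta$ is classical \cite{KKMS}. Put $y_0=0$ and $y_i=a_1+\dotsb+a_i$ for $i=1,2,3$. The planes $y_i-y_j\in\zz$ cut $\Ga_\delta$ into elementary tetrahedra. This is the {\em alcove triangulation}. It is induced by $-Q$, where
$$Q(a)=\sum_{0\leq i<j\leq3}(y_i-y_j)^2.$$

The other two are built from prisms, by the method of \cite[Section 4]{Vig}. Recall that for small $\eta>0$, the function $h+\eta\mu$ subdivides each cell of the subdivision induced by $h$ according to $\mu$.

\begin{lem}\label{lem:prism}
Let $F$ and $F'$ be lattice triangles in adjacent parallel lattice planes, each a translate of a positive multiple of the same elementary triangle. Let $\mu$ be a function which is affine on $F$ and on $F'$, with different slopes along each pair of parallel sides. Then:
\begin{enumerate}[a)]
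\item $\mu$ induces a triangulation of $\conv(F\cup F')$, in which some tetrahedron is the convex hull of a side of $F$ and a non-parallel side of $F'$.
\item Any lattice triangulation which refines it, and has all the lattice points as vertices, is elementary.
\end{enumerate}
Part b) also holds if $F'$ is a point.
\end{lem}
\begin{proof}
a) Any five of the six vertices include those of a quadrilateral face, and $\mu$ is not affine on these. So all maximal cells are tetrahedra. One contains $F$ and one contains $F'$. If the side lengths are $m$ and $m'$, these two have total volume $\frac16(m^2+m'^2)$, while the prism has volume $\frac16(m^2+mm'+m'^2)$. Hence there is another tetrahedron, and it must be of the stated kind.

b) All lattice points lie in $F\cup F'$. A tetrahedron of the refinement is therefore the convex hull of an elementary triangle in one plane and a point in the other, or of two primitive segments on non-parallel sides. Both have volume $\frac16$.
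\end{proof}

\begin{prop}\label{prop:triang}
Let $\delta\geq4$. Then $\Ga_\delta$ has
\begin{enumerate}[a)]
\item an RE-triangulation without diagonals,
\item an RE-triangulation with at least $\frac13\delta(\delta-1)(\delta-2)$ diagonals.
\end{enumerate}
\end{prop}
\begin{proof}
In both cases we specify two functions $h$ and $\mu$. We refine the subdivision induced by $h$ first by $\mu$, then by $-Q$, and finally by a generic function. Since $-Q$ is strictly concave, all lattice points will be vertices of the result.

a) Let $h=\min(1,a_1,a_2,a_3,a_4)$. Its domains of linearity are the simplex $\Ga'=\{a_1,\dotsc,a_4\geq1\}$ and the four polytopes $P_i=\conv(F_i\cup F_i')$, where $F_i'=\Ga'\cap\{a_i=1\}$. (For $\delta=4$, $\Ga'$ is a point.) Let $\mu$ be zero on $\partial\Ga_\delta$, and equal to $a_1+2a_2+3a_3+4a_4$ on $\Ga'$. The resulting triangulation is elementary on each $P_i$ by Lemma \ref{lem:prism}, and on $\Ga'$ it is the alcove triangulation. An edge with both endpoints in $\partial\Ga_\delta$ lies in some $P_i$. Its endpoints are then in $F_i$, so it is not a diagonal.

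b) Let $h=-a_3^2$, which cuts $\Ga_\delta$ into horizontal layers, and let $\mu=a_3(a_1+2a_2)$. Lemma \ref{lem:prism} applies to each layer, so the result is elementary. Consider the layer between the triangles of side lengths $m$ and $m-1$, where $m\geq2$, and the two sides given by Lemma \ref{lem:prism}a). Each lattice point of one side is joined by an edge to each lattice point of the other. If neither point is an endpoint of its side, then no facet of $\Ga_\delta$ contains both, and the edge is a diagonal. This gives $\sum_{m=2}^\delta(m-1)(m-2)=\frac13\delta(\delta-1)(\delta-2)$ diagonals.
\end{proof}

For $\delta=4$, the triangulation in a) is a cone triangulation, as in \cite[Example 6.8]{JRS}.

\section{Stresses of maximal rank}\label{sec:rank}
We first show that the space of real stresses varies continuously with $\la$. An {\em infinitesimal motion} of a graph with vertices $\hat a\in\rr^4$ is a family of vectors $v_a\in\rr^4$ such that $\inner{v_a-v_b}{\hat a-\hat b}=0$ for all edges $ab$. The graph is {\em infinitesimally rigid} if each such motion is the restriction of an infinitesimal isometry of $\rr^4$. We use the following consequence of Dehn's rigidity theorem (see \cite{Whi}): if all facets at a vertex of a convex 4-polytope are simplices, then the graph formed by the edges of these facets is infinitesimally rigid.

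\begin{lem}\label{lem:rigid}
Let $\kt$ be an RE-triangulation of $\Delta$, and $W$ the space of real solutions of {\rm(S1)} and {\rm(S2)}. For every $\la\in K(\kt)$, the map $W\to\rr^{\ka^\circ}$ given by $\om\mapsto\Omega_\om\la$ is surjective.
\end{lem}
\begin{proof}
Let $u\in\rr^{\ka^\circ}$ be orthogonal to the image, and put $u_a=0$ for $a\in\partial\Delta$. The linear form $\om\mapsto\inner{u}{\Omega_\om\la}$ is a combination of the equations (S1) and (S2). Comparing coefficients, we find vectors $m_a\in\rr^3$ such that
$$\inner{m_a-m_b}{a-b}+(u_a-u_b)(\la_a-\la_b)=0$$
for every inner edge $ab$. Here $m_a$ is a multiple of $\nu_a$ at facet points, and is zero at all other boundary points. It follows that the equation holds for boundary edges too. Thus $(m_a,u_a)$ is an infinitesimal motion of the lifted graph of $\kt$.

On the star of each $a\in\ka^\circ$, this motion is given by an infinitesimal isometry. The stars of two adjacent points share a tetrahedron, and an infinitesimal isometry is determined by its restriction to a hyperplane. Let $\ka'$ be a connected component of the graph induced on $\ka^\circ$. A single infinitesimal isometry then gives the motion on $\ka'$ and all its neighbours. Its linear part is skew-symmetric, so on this set $u_a$ is an affine function of $a\in\rr^3$. The vertices of the convex hull of the set are not in $\ka'$, so they lie in $\partial\Delta$, where $u$ vanishes. Hence $u=0$.
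\end{proof}

\begin{prop}\label{prop:maxrank}
For every $\delta\geq4$ there is a non-empty open subset $U$ of the cone of the alcove triangulation of $\Ga_\delta$, such that $S(\la)$ contains a stress of maximal rank for every rational $\la\in U$.
\end{prop}
\begin{proof}
We use homogeneous coordinates, with unit vectors $e_i$ indexed modulo 4. Any two lattice points of $\Ga_\delta$ which differ by $e_i-e_{i+1}$ are joined by an edge. Let $\om^0$ be $(-1)^i$ on the inner edges parallel to $e_i-e_{i+1}$, and zero on all others.

We check that $\om^0$ is a stress for $\la^0=-Q$. At an interior point the edges come in opposite pairs, which gives (S1). At a facet point $a\in F_i$, the only inner edges with non-zero value lead to $a+e_i-e_{i+1}$ and $a+e_i-e_{i-1}$. Their values are opposite, which gives (S2). Finally $Q(e_i-e_{i+1})=3$ for all $i$, so the sum in (S3) is
$$-2\sum_{i=1}^4(-1)^i\,Q(e_i-e_{i+1})=0.$$

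The row of $\Omega_{\om^0}$ indexed by $a\in\ka^\circ$ is the coefficient vector of the Laurent polynomial
$$z^a\sum_{i=1}^4(-1)^i\Bigl(\frac{z_i}{z_{i+1}}+\frac{z_{i+1}}{z_i}\Bigr).$$
Distinct monomial multiples of a non-zero Laurent polynomial are linearly independent. Hence $\om^0$ has maximal rank, and so does every vector close to it.

By Lemma \ref{lem:rigid}, the spaces of real stresses form a vector bundle over the cone. For $\la$ near $\la^0$ there is therefore a real stress near $\om^0$. If $\la$ is rational, this stress can be taken rational, and a multiple of it lies in $S(\la)$.
\end{proof}

\section{The class group of a smooth tropical surface}\label{sec:class}
In this section $\Delta$ is arbitrary, and $X=X_\la$. Let $C$ be a cycle on $X$. A neighbourhood in $X$ of a point of the 1-skeleton spans $\rr^3$. By Lemma \ref{lem:local}, two local equations of $C$ at such a point differ by a {\em unique} element of $\Aff$. Local equations can therefore be continued uniquely along paths in the 1-skeleton.

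Choose a local equation $\ph_p$ at each vertex $p$ of $X$. Its continuation along a bounded edge $pq$ has the form $\ph_q+g_{pq}$, with $g_{pq}\in\Aff$. This defines a 1-cochain $g$ on $X^b$. Its coboundary $dg$ does not depend on the choices: $dg(\sigma)$ is the function added to a local equation when it is continued once around $\partial\sigma$.

Let $\sigma$ be any 2-cell. The restrictions to $\sigma$ of the local equations are unique up to restrictions of elements of $\Aff$. As $\sigma$ is simply connected, they can be patched to a single function $\theta_\sigma$. It is affine on the cells of any subdivision containing $C$, hence rational. Near each vertex $p$ of $\sigma$ we have $\ph_p=\theta_\sigma+h_p$ on $\sigma$, for some $h_p\in\Aff$, and then
\begin{equation}\label{eq:h}
g_{pq}=h_p-h_q\quad\text{on $\sigma$, for each bounded edge $pq$ of $\sigma$.}
\end{equation}
In particular, if $\sigma=\sigma_{ab}$ is bounded, then $dg(\sigma)$ vanishes on $\sigma$. Since $b-a$ is primitive, there is a unique integer $\om_{ab}=\om_{ba}$ such that
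\begin{equation}\label{eq:dg}
dg(\sigma_{ab})=\om_{ab}\,(\ell_b-\ell_a).
\end{equation}
We write $\om(C)$ for this collection of integers. It is additive in $C$.

Condition (S2) comes from the behaviour of $C$ at infinity. Let $\sigma$ be a strip whose rays $\rho,\rho'$ have primitive direction $\nu$. We write $g(\rho,\rho')$ for the sum of $g$ along the bounded edges of $\sigma$, from $\rho$ to $\rho'$.

\begin{lem}\label{lem:strip}
Let $g$ be any $\Aff$-valued 1-cochain on $X^b$ satisfying \eqref{eq:dg}. Then $\om$ satisfies {\rm(S2)} if and only if there are integers $s(\rho)$, one for each unbounded edge of $X$, such that
\begin{equation}\label{eq:strip}
s(\rho)-s(\rho')=\partial_\nu\, g(\rho,\rho')\quad\text{for every strip.}
\end{equation}
\end{lem}
\begin{proof}
Fix a facet $F$ of $\Delta$, with primitive outward normal $\nu$. The unbounded edges and the strips of direction $\nu$ are the vertices and edges of the graph dual to the triangulation of $F$. The right hand side of \eqref{eq:strip} is a 1-cochain on this graph. The loops around the facet points of $F$ generate the cycles of the graph, so \eqref{eq:strip} is solvable exactly when the cochain sums to zero on each of these loops.

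For a facet point $a$, the faces of $R_a$ are the strips of its loop and the bounded cells $\sigma_{ab}$. Since $\partial\partial R_a=0$, the sum in question is, up to sign,
$$\partial_\nu\textstyle\sum_b dg(\sigma_{ab})=\sum_b\om_{ab}\inner{b-a}{\nu}.$$
This proves the lemma.
\end{proof}

\begin{theo}\label{theo:class}
The map $C\mapsto\om(C)$ induces an isomorphism $\Cl(X_\la)\to S(\la)$. If $\la$ is rational, then every class contains a cycle defined over $\qq$.
\end{theo}
\begin{proof}
We first show that $\om(C)$ is a stress. For $a\in\ka^\circ$, the coboundary $dg$ sums to zero over $\partial R_a$. Thus $\sum_b\om_{ab}(\ell_b-\ell_a)=0$, which is (S1) together with (S3). For an unbounded edge $\rho$ with vertex $p$, let $s(\rho)$ be the slope at infinity of the continuation of $\ph_p$ along $\rho$. On a strip $\sigma$, the function $\theta_\sigma$ is Lipschitz, so it has the same slope at infinity on both rays. Then \eqref{eq:h} gives \eqref{eq:strip}, and (S2) follows.

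If $C=\dv\ph$, we may take $\ph_p=\ph$ for all $p$, so $\om(C)=0$. Conversely, suppose $\om(C)=0$. Then $g$ is a cocycle, hence a coboundary by Lemma \ref{lem:top}. After changing the $\ph_p$ we have $g=0$. By \eqref{eq:h}, each $\theta_\sigma$ can then be chosen to agree with the $\ph_p$, and their continuations, along all of $\partial\sigma$. These functions glue to a rational function on $X$ with divisor $C$.

It remains to construct a cycle from a given $\om\in S(\la)$. By (S1), (S3) and Lemma \ref{lem:top}, there is a cochain $g$ satisfying \eqref{eq:dg}. By Lemma \ref{lem:strip}, there are integers $s(\rho)$ satisfying \eqref{eq:strip}. For each vertex $p$ we now define a function $\ph_p$, with $\ph_p(p)=0$, on the cells containing $p$.

On an unbounded edge $\rho$ at $p$, let $\ph_p$ be linear with slope $s(\rho)$. For each bounded edge $pq$, let $\ph_p$ be any rational function on it with values $0$ at $p$ and $g_{pq}(q)$ at $q$, and put $\ph_q=\ph_p-g_{pq}$ there.

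Next let $\sigma$ be a 2-cell. We can choose $h_p\in\Aff$, for the vertices $p$ of $\sigma$, so that \eqref{eq:h} holds. Indeed, either the bounded edges of $\sigma$ form a path, or $\sigma$ is bounded and $dg(\sigma)$ vanishes on it. The functions $\ph_p-h_p$ then glue to a rational function on $\partial\sigma$. This function is Lipschitz for the Euclidean distance. That is automatic unless $\sigma$ is a strip, and for a strip, \eqref{eq:strip} says that the two slopes at infinity agree. Extend it to a rational function $\theta_\sigma$ by Lemma \ref{lem:extend}, and put $\ph_p=\theta_\sigma+h_p$ on $\sigma$.

Now $\ph_p-\ph_q$ is affine on every 2-cell containing $p$ and $q$, and it equals $g_{pq}$ on all three 2-cells at an edge $pq$. So the divisors of the $\ph_p$, taken on the open stars of the vertices, glue to a cycle $C$. Its cochain is $g$, and therefore $\om(C)=\om$. If $\la$ is rational, the whole construction can be carried out with rational constant terms.
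\end{proof}

Theorem \ref{theo:class} may be regarded as an explicit version, for surfaces in $\rr^3$, of the Lefschetz $(1,1)$-theorem of \cite{JRS}. Condition (S3) takes the place of the vanishing of the wave homomorphism.

\section{Curves on very general tropical surfaces}\label{sec:general}
We call $X_\la$ {\em very general} if the numbers $\la_a$ are linearly independent over $\qq$. For an RE-triangulation $\kt$, let $D(\kt)$ be the lattice of integer-valued functions on the diagonals which, extended by zero, satisfy (S2).

\begin{theo}\label{theo:general}
For every $\la\in K(\kt)$, the group $\Cl(X_\la)$ contains $D(\kt)$. If $X_\la$ is very general, then $\Cl(X_\la)=D(\kt)$.
\end{theo}
\begin{proof}
Diagonals do not occur in (S1) or (S3), so $D(\kt)\sub S(\la)$. If $X_\la$ is very general and $\om\in S(\la)$, then (S3) forces $\om_{ab}=0$ whenever $a\in\ka^\circ$. Thus $\om\in D(\kt)$. Now apply Theorem \ref{theo:class}.
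\end{proof}

A {\em tropical curve of degree $e$} is a cycle with positive weights whose rays have the directions $\nu_1,\dotsc,\nu_4$, with total weight $e$ in each direction. Tropical lines have degree 1.

\begin{lem}\label{lem:degree}
If a tropical curve of degree $e$ is principal on a smooth tropical surface $X$ of degree $\delta$, then $\delta$ divides $e$.
\end{lem}
\begin{proof}
Let the curve be $C=\dv\ph$. Any ray in $X$ of direction $\nu_i$ eventually lies in a 2-cell dual to an edge in $F_i$. On each such cell $\ph$ is Lipschitz, and these cells are connected to each other through edges of direction $\nu_i$. Hence $\ph$ has the same slope $s_i\in\zz$ at infinity on all rays of that direction.

Let $h$ be a generic tropical polynomial of degree 1. By the tropical B\'ezout theorem, $C'=\dv(h|_X)$ is a curve of degree $\delta$. Intersections with rational functions commute \cite{AR}, so the divisor of $h$ on $C$ equals the divisor of $\ph$ on $C'$. The degree of the divisor of a function on a curve is the weighted sum of its slopes at infinity. Therefore $e=\delta(s_1+s_2+s_3+s_4)$.
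\end{proof}

\begin{theo}\label{theo:NL}
Let $\delta\geq4$.
\begin{enumerate}[a)]
\item There is an RE-triangulation of $\Ga_\delta$ such that $\Cl(X)=0$ for every very general $X$ dual to it. On such a surface, every tropical curve has degree divisible by $\delta$.
\item There is an RE-triangulation of $\Ga_\delta$ such that every $X$ dual to it has
$$\rank\Cl(X)\geq\tfrac13(\delta-1)(\delta-2)(\delta-6).$$
\end{enumerate}
\end{theo}
\begin{proof}
Apply Theorem \ref{theo:general} to the triangulations of Proposition \ref{prop:triang}. For the first one $D(\kt)=0$, and a) follows with Lemma \ref{lem:degree}. For the second, $D(\kt)$ is defined by $2(\delta-1)(\delta-2)$ equations, one for each facet point, in at least $\frac13\delta(\delta-1)(\delta-2)$ unknowns.
\end{proof}

\begin{ex}
By Theorem \ref{theo:general} and Lemma \ref{lem:degree}, a very general surface of degree $\delta\geq2$ can contain a tropical line only if its triangulation has a diagonal. The surfaces with infinitely many lines in \cite{Vig} are dual to triangulations containing the tetrahedron with vertices $(0,0,0)$, $(0,0,1)$, $(\delta-1,1,0)$ and $(1,0,\delta-1)$. The edge from $(0,0,1)$ to $(\delta-1,1,0)$ is indeed a diagonal. Neither endpoint is a facet point, so it supports a stress by itself.

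For $\delta=2$ there are no interior points or facet points, and exactly one diagonal \cite[Section 7]{Vig}. Hence every smooth tropical quadric has class group $\zz$, which is also the quotient of $\Pic(\pp^1\times\pp^1)$ by the hyperplane class.
\end{ex}

\begin{remark}
In Theorem \ref{theo:NL}a), no open set of surfaces has trivial class group. By Euler's formula, an RE-triangulation of $\Ga_\delta$ has $p_g+\delta^3-2\delta^2+1$ inner edges, where $p_g=\binom{\delta-1}{3}$. Definition \ref{def:stress} imposes $4p_g+2(\delta-1)(\delta-2)$ equations. For every rational $\la$ it follows that $\rank\Cl(X_\la)\geq\frac12\delta(\delta-1)^2$.
\end{remark}

\section{Lifting tropical cycles}\label{sec:lift}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$, and let $K$ be an algebraic closure of its fraction field. There is no restriction on the characteristics. In this section $\Delta$ is arbitrary and $\la$ is rational. A {\em lift} of $X=X_\la$ is a surface
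$$V=\Bigl\{\sum_{a\in\ka}u_az^a=0\Bigr\}\sub(K^*)^3,\qquad\text{where }\val(u_a)=-\la_a.$$
We tropicalize by the map $-\val$, so that $\Trop(V)=X$. A divisor $D$ on $V$ gives a cycle $\Trop(D)$ on $X$, which is defined over $\qq$ and additive in $D$.

\subsection{Semistable models}\label{sec:models}
We recall some standard constructions; see \cite{Gub}, \cite{HK} and \cite[Chapter 6]{MS}. We may replace $R$ by its normalization in a finite extension, and rescale $\val$, $\la$ and $\rr^3$ so that a uniformizer $t$ has valuation 1. Stresses are not affected.

Suppose finitely many cycles on $X$, defined over $\qq$, are given. After such an extension, there is a subdivision $\Sigma$ of $\rr^3$ with the following properties:
\begin{itemize}
\item $X$ and the given cycles are unions of cells, and all vertices are in $\zz^3$,
\item the closed cones over the cells, placed at height 1 in $\rr^3\times\rr_{\geq0}$, generate a unimodular fan,
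\item the toric scheme $Y$ over $R$ defined by this fan is projective.
\end{itemize}
This is toric semistable reduction \cite{KKMS}. (One starts from an arrangement of planes, resolves its fan, and applies the Knudsen--Mumford--Waterman theorem to the bounded cells. Each step is projective.) From now on, $w$, $\ep$ and $\tau$ denote vertices, edges and 2-cells of $\Sigma$ which lie in $X$.

The scheme $Y$ is regular. Its special fibre is reduced, has simple normal crossings, and consists of one torus orbit $O_\sigma$ of dimension $3-\dim\sigma$ for each $\sigma\in\Sigma$. Let $c_a$ be units in an $R$-algebra $\La$. Then $\sum c_at^{-\la_a}z^a$ is a section of the toric line bundle on $Y_\La$ defined by $f$. It does not vanish identically on any orbit of any fibre, so its zero scheme $\kx$ is flat and projective over $\La$.

Let $Z$ be a geometric fibre of $\kx$ over $t=0$, with ground field $\kappa$. On $O_\sigma$, its equation consists of the terms for which $\sigma\sub R_a$. Their exponents are the vertices of an elementary simplex. So $Z\cap O_\sigma$ is empty unless $\sigma\sub X$, and otherwise has the equation $1+z_1+\dotsb+z_j=0$ in suitable coordinates. In particular $Z$ meets all orbits transversally. Let $Z_\sigma$ be the closure of $Z\cap O_\sigma$. Then $Z_w$ is a smooth rational surface, $Z_\ep\simeq\pp^1$, and $Z_\tau$ is a point.

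Thus $Z=\bigcup Z_w$ has simple normal crossings. Its dual complex $\Sigma^b$ consists of the bounded cells of $\Sigma$ in $X$, and is a deformation retract of $X$. There is an exact sequence
\begin{equation}\label{eq:MV}
0\to\ko_Z\to\bigoplus_w\ko_{Z_w}\to\bigoplus_{\ep\in\Sigma^b}\ko_{Z_\ep}\to\bigoplus_{\tau\in\Sigma^b}\ko_{Z_\tau}\to0.
\end{equation}
The last three terms have no higher cohomology, so $H^i(Z,\ko_Z)=H^i(X,\kappa)$. By Lemma \ref{lem:top},
\begin{equation}\label{eq:h2}
h^2(Z,\ko_Z)=p_g.
\end{equation}

The toric prime divisors of $Y$ are indexed by the vertices of $\Sigma$ and by the primitive directions $\nu$ of its unbounded edges. Let $\ph$ be a rational function on the union of the cells in $X$ containing a given cell $\sigma$, affine on each of them and integral at the vertices. Put
$$[\ph]=\textstyle\sum_w\ph(w)\,Y_w+\sum_\nu(\partial_\nu\ph)\,Y_\nu,$$
summing over the vertices and directions of these cells. For $g=\inner{m}{x}+r$ with $r\in\zz$, let $\chi^g=t^{-r}z^m$. Then $[g]=-\dv\chi^g$ near $Z_\sigma$. For an edge $\ep$ containing $\sigma$ we have
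\begin{equation}\label{eq:deg}
\deg\ko([\ph])|_{Z_\ep}=\text{the weight of $\dv\ph$ on $\ep$.}
\end{equation}
To see this, subtract an affine function so that $\ph$ vanishes on $\ep$. Then $[\ph]$ has one term for each $\tau$ adjacent to $\ep$, apart from terms disjoint from $Z_\ep$. This term meets $Z_\ep$ transversally in $Z_\tau$, and its coefficient is the slope of $\ph$ into $\tau$.

Finally, suppose that $\La$ is $R$ or a finite extension of it, so that $\kx$ is a model of a lift $V$. We use the following description of tropicalization \cite[Sections 11--13]{Gub}, \cite[Chapter 6]{MS}:
\begin{quote}
(T) Let $D$ be an effective divisor on $V$, with closure $\overline D$ in $\kx$. Then $\Trop(D)$ lies in the 1-skeleton of $\Sigma$ if and only if $\overline D$ avoids the points $Z_\tau$. In that case, its weight on an edge $\ep$ with vertex $w$ is the intersection number of $\overline D\cap Z_w$ and $Z_\ep$ on $Z_w$.
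\end{quote}

A first consequence is the well known specialization of linear equivalence (cf. \cite{Car}).

\begin{lem}\label{lem:spec}
For every lift $V$ of $X$, tropicalization induces a homomorphism $\Cl(V)\to\Cl(X)$.
\end{lem}
\begin{proof}
Let $D$ be the divisor of a rational function $G$ on $V$. Choose $R$ and $\Sigma$ so that $V$ and $G$ are defined over the fraction field of $R$, and all components of $D$ tropicalize into the 1-skeleton of $\Sigma$. By transversality, $\kx$ is regular, and the toric divisors cut out a divisor with simple normal crossings on it. The divisor of $G$ on $\kx$ is $\overline D+E$, with $E$ supported on this boundary.

We define a rational function $\psi$ on $X$, affine on the cells of $\Sigma$. Its value at $w$ is the multiplicity of $Z_w$ in $E$. Its slope on an unbounded edge $\ep$ is the multiplicity of the horizontal boundary component containing $Z_\ep$. Two parallel unbounded edges of a cell $\tau$ get the same slope, because their curves meet in $Z_\tau$ and so lie on the same component. Hence $\psi$ is well defined. Near each $Z_\ep$ we have $E=[\psi]|_\kx$. Since $\overline D+E$ has degree zero on $Z_\ep$, (T) and \eqref{eq:deg} give $\Trop(D)=-\dv\psi$.
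\end{proof}

\subsection{Line bundles on the special fibre}
Let $C$ be a cycle on $X$ in the 1-skeleton of $\Sigma$, and let $\om=\om(C)$. At each vertex $w$, choose a local equation $\ph_w$ of $C$ with $\ph_w(w)=0$, and extend it affinely over the cells of $X$ containing $w$. Put
$$L_w=\ko([\ph_w])|_{Z_w}.$$
By \eqref{eq:deg}, the degree of $L_w$ on $Z_\ep$ is the weight of $C$ on $\ep$. The obstruction to gluing these bundles is a period of the kind studied in \cite{FS} for degenerate K3 surfaces. We can express it by the stress:

\begin{lem}\label{lem:glue}
There is a line bundle on $Z$ whose restriction to each $Z_w$ is isomorphic to $L_w$, if and only if
\begin{equation}\label{eq:period}
\prod_b\Bigl(-\frac{c_b}{c_a}\Bigr)^{\om_{ab}}=1\quad\text{in $\kappa$, for all $a\in\ka^\circ$.}
\end{equation}
\end{lem}
\begin{proof}
By the multiplicative form of \eqref{eq:MV}, such a bundle amounts to isomorphisms $L_w|_{Z_\ep}\to L_{w'}|_{Z_\ep}$, one for each bounded edge $\ep=ww'$, whose composition around each triangle $\tau$ is the identity at $Z_\tau$.

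For each bounded edge choose $g_{ww'}=-g_{w'w}\in\Aff$ equal to $\ph_w-\ph_{w'}$ on the cells of $X$ containing $\ep$. This is possible by Lemma \ref{lem:local}, and the constant term is an integer. Near $Z_\ep$ we have $[\ph_w]-[\ph_{w'}]=-\dv\chi^{g_{ww'}}$. So multiplication by $\chi^{-g_{ww'}}$ is an isomorphism $L_w|_{Z_\ep}\to L_{w'}|_{Z_\ep}$. Since $Z_\ep\simeq\pp^1$, all other isomorphisms are its multiples by $\kappa^*$.

Let $\tau\sub\sigma_{ab}$ be a triangle, oriented like $\sigma_{ab}$. The sum of the $g_{ww'}$ around $\tau$ vanishes on $\tau$, so it equals $n_\tau(\ell_b-\ell_a)$ for an integer $n_\tau$. The point $Z_\tau$ is given by $c_a\chi^{\ell_a}+c_b\chi^{\ell_b}=0$. Therefore the composition around $\tau$ is multiplication by
$$\gamma(\tau)=(-c_b/c_a)^{n_\tau}.$$
The bundle exists exactly when $\gamma$ is a coboundary on $\Sigma^b$ with coefficients in $\kappa^*$. By Lemma \ref{lem:top}, this means that the product of $\gamma$ over each sphere $\partial R_a$ is 1.

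Finally, let $\sigma_{ab}$ be bounded, and add up the relations defining $n_\tau$ for all $\tau\sub\sigma_{ab}$. The interior edges cancel. What remains is the function added to a local equation when it is continued around $\partial\sigma_{ab}$. By \eqref{eq:dg} we get $\sum_{\tau\sub\sigma_{ab}}n_\tau=\om_{ab}$. Hence the product of $\gamma$ over $\partial R_a$ is the left hand side of \eqref{eq:period}.
\end{proof}

The matrix of exponents of the $c_b$ in \eqref{eq:period} is the stress matrix $\Omega_\om$.

\subsection{The lifting theorem}
We move the line bundle off the special fibre by a dimension count, which follows Deligne's argument for lifting K3 surfaces \cite{Del2}. It rests on a standard bound from deformation theory.

\begin{lem}\label{lem:obstr}
Let $\kx$ be flat and projective over a complete noetherian local ring $(\La,\mm)$, and let $L$ be a line bundle on the closed fibre $Z$. Then $L$ extends to $\kx\otimes\La/I$, for some ideal $I\sub\mm$ generated by at most $h=h^2(Z,\ko_Z)$ elements.
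\end{lem}
\begin{proof}
Put $I_1=\mm$ and $L_1=L$. Given an extension $L_n$ over $\La/I_n$, the obstruction to extending it over $\La/\mm I_n$ lies in $H^2(Z,\ko_Z)\otimes I_n/\mm I_n$. Let $I_{n+1}/\mm I_n$ be the span of its $h$ components. Then $L_n$ extends to a bundle $L_{n+1}$ over $\La/I_{n+1}$.

Let $I=\bigcap I_n$. We have $\mm^n\sub I_n$, and by Chevalley's lemma, for each $r$ we have $I_n\sub I+\mm^r$ when $n$ is large. Grothendieck's existence theorem therefore turns the $L_n$ into a line bundle over $\La/I$. For large $r$ and $n$, the Artin--Rees lemma gives
$$I\cap\mm I_n\sub\mm I+(I\cap\mm^{r+1})=\mm I.$$
So $I/\mm I$ embeds in $I_{n+1}/\mm I_n$, which has dimension at most $h$.
\end{proof}

\begin{theo}\label{theo:lift}
Let $\la$ be rational, and let $C$ be a cycle on $X_\la$, defined over $\qq$, whose stress $\om$ has maximal rank. Then there are a lift $V$ of $X_\la$ and a divisor $D$ on $V$ such that $\Trop(D)=C$. Moreover:
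\begin{enumerate}[a)]
\item If $J\sub\ka$ indexes $p_g$ linearly independent columns of $\Omega_\om$, then the coefficients $u_a$ with $a\notin J$ may be any given elements of valuation $-\la_a$.
\item $D=D_1-D_2$, where $D_1$ is effective and $D_2$ is cut out on $V$ by a Laurent polynomial.
\end{enumerate}
\end{theo}
\begin{proof}
Fix $J$ and the coefficients outside $J$. Enlarge $R$ so that its fraction field contains them, and choose $\Sigma$ for the cycle $C$ as in Section \ref{sec:models}. For $a\notin J$, write $u_a=c_at^{-\la_a}$ with $c_a\in R^*$.

Regard \eqref{eq:period} as $p_g$ equations in the $p_g$ unknowns $c_a$, $a\in J$. Its matrix of exponents has non-zero determinant. So it has a solution in $(k^*)^J$, and every solution in an extension field of $k$ is defined over $k$. Lift one solution to elements $c_a^0\in R^*$, and put
$$\La=R[[x_a:a\in J]],\qquad c_a=c_a^0+x_a\quad(a\in J).$$
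Let $\kx$ be the corresponding family over $\La$. By Lemma \ref{lem:glue}, its closed fibre has a line bundle restricting to the $L_w$. By Lemma \ref{lem:obstr} and \eqref{eq:h2}, this extends to a line bundle $\kl$ over $\La/I$, where $I$ has at most $p_g$ generators. Since $\dim\La=p_g+1$, we have $\dim\La/I\geq1$.

We claim that $\La_0=\La/(I,t)$ has dimension zero. Over $\La_0$, each component $Z_w$ is a smooth projective family whose closed fibre has $H^1(\ko)=0$. Line bundles on it are therefore determined by their restrictions to the closed fibre. Hence $\kl|_{Z_w}\simeq L_w$ over all of $\La_0$. Now let $\mathfrak p$ be a prime ideal of $\La_0$. Lemma \ref{lem:glue}, applied to the geometric fibre over $\mathfrak p$, shows that \eqref{eq:period} holds modulo $\mathfrak p$. So each $x_a$ is congruent modulo $\mathfrak p$ to an element of $k$. This element is zero, as $\mathfrak p$ lies in the maximal ideal. Thus $\mathfrak p$ is maximal, and the claim is proved.

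It follows that $\La/I$ is finite over $R$, and has a one-dimensional quotient domain in which $t\neq0$. The normalization $R'$ of this domain is a discrete valuation ring, finite over $R$, which we embed in $K$. We obtain a model $\kx'$ over $R'$ of a lift $V$ as in a). It carries a line bundle $\kl$ whose degree on each $Z_\ep$ is the weight of $C$ on $\ep$.

Choose an ample toric line bundle $\kh$ on $Y$ such that $\kh$ and $\kl\otimes\kh|_{\kx'}$ are generated by global sections. Since $k$ is infinite, $\kl\otimes\kh|_{\kx'}$ and $\kh$ have sections $s_1$ and $s_2$ which vanish at none of the finitely many points $Z_\tau$. Every component of the toric boundary of $\kx'$, vertical or horizontal, contains such a point. So the zero scheme of $s_i$ on $\kx'$ is the closure of an effective divisor $D_i$ on $V$. By (T), the cycle $\Trop(D_1-D_2)$ lies in the 1-skeleton of $\Sigma$, and its weight on $\ep$ is $\deg\kl|_{Z_\ep}$. Hence it equals $C$. As $s_2$ is given by a Laurent polynomial, this also proves b).
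\end{proof}

If $\Delta$ has no interior lattice points, the condition on the rank is empty. This is the case for surfaces of degree at most three.

\section{The Noether--Lefschetz locus in any characteristic}\label{sec:dense}
We can now combine the preceding results.

\begin{theo}\label{theo:dense}
Let $k$ be an algebraically closed field, and let $\delta\geq4$. The smooth surfaces of degree $\delta$ in $\pp^3_k$ with Picard number at least two are Zariski dense in the space of all surfaces of degree $\delta$.
\end{theo}
\begin{proof}
Take $R=k[[t]]$, and let $\la$ be a rational point of the open set $U$ of Proposition \ref{prop:maxrank}. By Theorem \ref{theo:class}, there is a cycle $C$ on $X_\la$, defined over $\qq$, whose stress has maximal rank. This stress is non-zero, since $p_g\geq1$, so $C$ has infinite order in $\Cl(X_\la)$. Theorem \ref{theo:lift} gives a lift $V$ with a divisor $D$ such that $\Trop(D)=C$. By Lemma \ref{lem:spec}, $D$ has infinite order in $\Cl(V)$.

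Let $\overline V$ be the closure of $V$ in $\pp^3_K$. Every face of $\Ga_\delta$ has an elementary triangulation. So the intersection of $\overline V$ with each torus orbit of $\pp^3$ has smooth initial degenerations, and is itself smooth. Hence $\overline V$ is smooth, and meets the coordinate planes in smooth, and therefore irreducible, curves. It follows that $\Cl(V)=\Pic(\overline V)/\zz H$, where $H$ is the hyperplane class. Since $H^1(\overline V,\ko)=0$, numerically trivial classes are torsion. Thus $\overline V$ has a line bundle $M$ which is numerically independent of $H$. By the Hodge index theorem,
\begin{equation}\label{eq:index}
(M\cdot H)^2\neq M^2\cdot H^2.
\end{equation}

Suppose that a non-zero homogeneous polynomial $P\in k[u_a:a\in\ka]$ vanishes on all smooth surfaces over $k$ with Picard number at least two. The pair $(\overline V,M)$ extends to a smooth family with a line bundle over a finitely generated $k$-subalgebra of $K$. Intersection numbers are constant in this family, so by \eqref{eq:index} all its closed fibres have Picard number at least two. By the Nullstellensatz, $P$ vanishes at the coefficients of $\overline V$.

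The non-zero coefficients of $P$ have valuation zero, while $\val(u_a)=-\la_a$. So there are two distinct exponent vectors $\alpha,\beta$ of $P$ with $\inner{\alpha-\beta}{\la}=0$. This places all rational points of $U$ in a fixed finite union of hyperplanes, which is impossible as $U$ is open and non-empty.
\end{proof}

\end{document}
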